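\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\N}{\mathcal N}
\newcommand{\Rel}{\mathcal R}
\newcommand{\Cl}{\mathcal C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title{Coactions That Are Both Maximal and Normal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a linear group over any field, a hyperbolic group, or a
mapping class group, with the discrete topology. An action of $G$ on an
arbitrary $C^*$-algebra has the same full and reduced crossed products
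if and only if it is amenable. Equivalently, a coaction of $G$ is both
maximal and normal if and only if its Fell bundle has Exel's
approximation property. The proof rests on a Tits alternative for
cocycles of measured groupoids.
\end{abstract}

\maketitle

\section{Introduction}

Crossed-product duality for a coaction may hold with the full crossed
product by the dual action, or with the reduced one. Echterhoff,
Kaliszewski and Quigg \cite{EKQ} called the coaction \emph{maximal} in
the first case, identified the second case with \emph{normality}, and
placed every nondegenerate coaction between a maximal one and a normal
one. These two ends coincide exactly when the dual action has
\emph{weak containment}, that is, when the regular representation of
its full crossed product is faithful. Amenable actions have weak
containment \cite{AD87}, and Hulanicki's theorem suggests a converse.
This is the weak containment problem of Anantharaman-Delaroche
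\cite{AD02}. For Fell bundles over discrete groups it asks whether
$C^*(\A)=C^*_r(\A)$ forces the approximation property of Exel
\cite{Exe}.

For exact discrete groups and unital \emph{commutative} algebras the
converse is due to Matsumura \cite{Mat}. Buss, Echterhoff and Willett
\cite{BEW} extended it to all commutative algebras and exact locally
compact groups. For a noncommutative algebra $A$ they obtained
amenability from the stronger hypothesis that
$A\otimes_{\max}A^{\mathrm{op}}$ has weak containment, and they showed
that weak containment for $A$ alone is not enough for the connected
group $\mathrm{PSL}(2,\mathbb C)$. The algebra $A=\ell^\infty(G)$ has
recently been treated without assuming exactness \cite{FLZ}. To our
knowledge, the converse for all $A$ has not been established for any
nonamenable group, not even for the free group on two generators.

Let $\Cl$ be the smallest class of discrete groups which contains the
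amenable groups, the linear groups over all fields, the hyperbolic
groups and the mapping class groups of orientable surfaces of finite
type, and which is closed under subgroups, extensions, directed unions,
amalgamated free products and HNN extensions. We prove
(Theorem~\ref{main}) that \emph{for $G\in\Cl$, an action of $G$ on any
$C^*$-algebra has weak containment if and only if it is amenable}.
No separability or nuclearity is assumed. We do not settle the problem
for all discrete groups.

The proof has two independent halves. The first is a measurable form of
the Tits alternative: a nonamenable measure-preserving action of a
countable group in $\Cl$ contains a free subgroupoid which is too large
to be amenable. Gaboriau and Lyons \cite{GL} raised this kind of
question for general equivalence relations. Positive answers are known
after passing to a Bernoulli extension \cite{GL,BHI}, which is not
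available here, and for relations acting on bundles of hyperbolic
spaces \cite{Bow}. The last result essentially covers hyperbolic
groups; our main work is on linear groups. The second half shows that
weak containment rules out such subgroupoids on a space built from the
flow of weights of $A^{**}$. It starts from the use of Arveson's
theorem in \cite{Mat,BEW}. Forests also stand in for free subgroups in
\cite{EM}.

Section~2 introduces the groupoids and random walks that we need, and
Section~3 proves the alternative. Section~4 contains the main theorem,
and Section~5 translates it to coactions and Fell bundles.

\subsubsection*{Notation}

We follow \cite{EKQ} for crossed products and coactions, and $G$ is
always discrete. An action $\alpha$ on a von Neumann algebra $M$ is
\emph{amenable} if there is an equivariant conditional expectation
$\ell^\infty(G,M)\to M$. By \cite[Th\'eor\`eme~3.3]{AD87} this depends
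only on the centre $Z(M)$, and it holds if and only if there is a net
of finitely supported functions $\xi_i\colon G\to Z(M)$ with
\begin{equation}\label{amen}
\sum_h\xi_i(h)^*\xi_i(h)\le1,\qquad
\sum_h\xi_i(h)^*\alpha_g(\xi_i(g^{-1}h))\to1
\quad\text{ultraweakly for all }g.
\end{equation}
An action on a $C^*$-algebra $A$ is amenable if the action on $A^{**}$
is. If $G$ is exact, then for every finite $S\subseteq G$ and
$\epsilon>0$ there are $f_h\in\ell^\infty(G)_+$, zero for all but
finitely many $h\in G$, with
\begin{equation}\label{exact}
\sum_hf_h=1,\qquad \sum_h|g\cdot f_h-f_{gh}|\le\epsilon\quad(g\in S);
\end{equation}
see \cite[Section~5.1]{BO}. All groups in $\Cl$ are exact, by
\cite[Chapter~5]{BO} and \cite{GHW,Ham09,Kid}.

\section{Thin groupoids}

A \emph{measured groupoid} is a standard Borel groupoid $\G$ with
countable source fibres, together with an invariant $\sigma$-finite
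measure $\mu$ on its unit space $X$. We discard null sets freely. A
\emph{bisection} is a Borel subset of $\G$ on which the source and
range maps are injective. A \emph{cocycle} is a Borel homomorphism from
$\G$ to a group.

\begin{defn}
Let $\mu(Y)<\infty$. A \emph{forest over $Y$} is a finite family
$a_1,\dots,a_n$ of bisections of $\G|_Y$ such that no nonempty reduced
word in the $a_i^{\pm1}$, evaluated as a bisection, contains a unit.
Its \emph{cost} is the sum of the measures of the sources of the $a_i$.
We call $\G$ \emph{thin} if, for every such $Y$, every forest over $Y$
has cost at most $\mu(Y)$.
\end{defn}

Subgroupoids and restrictions of thin groupoids are clearly thin.

\begin{defn}
Let $G$ be countable and let $L$ be a countable $G$-set. A cocycle
$c\colon\G\to G$ is \emph{$L$-amenable} if there are Borel maps
$\zeta^n\colon X\to\Prob(L)$ such that
\[
\|c(\gamma)\zeta^n_x-\zeta^n_{x'}\|_1\to0
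\quad\text{for almost every arrow }\gamma\colon x\to x'.
\]
It is \emph{amenable} if this holds for $L=G$. We say that $G$
satisfies the \emph{measured Tits alternative} if every cocycle from a
thin groupoid to $G$ is amenable. An uncountable group satisfies the
alternative if its countable subgroups do.
\end{defn}

It is equivalent to ask for convergence in measure, for a finite
measure in the natural class on $\G$, so we may use diagonal sequences.

\begin{lem}\label{local}
If $X$ is covered by countably many sets $Y$ such that $c$ is
$L$-amenable on $\G|_Y$, then $c$ is $L$-amenable. In particular this
holds if every set of positive measure contains such a set $Y$ of
positive measure.
\end{lem}

\begin{proof}
For $x$ in the saturation of $Y$, choose in a Borel way an arrow
$\gamma_x$ from $x$ to a point $y(x)\in Y$. The measures
$c(\gamma_x)^{-1}\zeta^n_{y(x)}$ show that $c$ is $L$-amenable on the
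saturation. Now make the saturations disjoint.
\end{proof}

\begin{lem}\label{stab}
Suppose that all stabilizers of the $G$-set $L$ satisfy the measured
Tits alternative. Then every $L$-amenable cocycle $c$ on a thin
groupoid is amenable.
\end{lem}

\begin{proof}
Let $\G$ act on $X\times L$ through $c$. The restriction of the
resulting groupoid to $X\times\{l\}$ is the thin groupoid
$c^{-1}(G_l)$, on which $c$ is amenable. By Lemma~\ref{local}, $c$ is
amenable over $X\times L$, say by means of $\xi^m_{x,l}\in\Prob(G)$. If
$\zeta^n$ witnesses $L$-amenability, the defect of
$x\mapsto\sum_l\zeta^n_x(l)\xi^m_{x,l}$ at $\gamma\colon x\to x'$ is at
most
\[
\sum_l\zeta^n_x(l)\,\|c(\gamma)\xi^m_{x,l}-\xi^m_{x',c(\gamma)l}\|_1
+\|c(\gamma)\zeta^n_x-\zeta^n_{x'}\|_1.
\]
Let $m\to\infty$ and then $n\to\infty$.
\end{proof}

For the rest of this section, $\G$ is thin and $0<\mu(X)<\infty$.
Choose a countable group $\Gamma$ of bisections, each with source and
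range $X$, whose union is $\G$. To obtain one, cut $\G$ into countably
many bisections that either consist of isotropy or have disjoint source
and range, and complete them with inverses and units. Fix a symmetric
probability measure $\rho$ of full support on $\Gamma$, and put
$\rho_n=\frac1n\sum_{j=1}^n\rho^{*j}$. These measures are symmetric and
commute, and
\begin{equation}\label{cesaro}
\lim_n\|\rho_n*\rho_m-\rho_n\|_1=0\quad\text{for each }m.
\end{equation}

A \emph{cover} is a Borel set $Y\subseteq X\times F$ of positive
measure, with $F$ finite, on which $\G$ acts over the projection to
$X$. Then $\Gamma$ preserves the normalized product measure $dy$ on
$Y$. If a cocycle on $\G$ becomes $L$-amenable on a cover, then
averaging over the fibres shows that it is $L$-amenable on the image of
that cover.

Let $Y$ be a cover and let $c$ be a cocycle from $\G\ltimes Y$ to a
Polish group $H$. We write $c(s,y)$ for its value on the arrow of
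$s\in\Gamma$ at $y$. Suppose $H$ acts continuously on a compact
metrizable space $Z$, and let $z_0\in Z$. Let $\nu^n_y$ be the law of
$c(s,y)^{-1}z_0$ when $s$ has law $\rho_n$. Along a subsequence, to
which we always restrict $n$, these fields converge in the weak$^*$
topology of $L^1(Y,C(Z))^*$ to a field of probability measures $\nu_y$,
the \emph{limit field}. By \eqref{cesaro},
\begin{equation}\label{stat}
\nu_y=\sum_t\rho(t)\,c(t,y)^{-1}\nu_{ty}.
\end{equation}
For a Borel set $E\subseteq Y\times Z$ with closed sections $E_y$,
approximation from above by functions continuous in the second variable
gives
\begin{equation}\label{port}
\limsup_n\int\nu^n_y(E_y)\,dy\le\int\nu_y(E_y)\,dy.
\end{equation}

The next lemma is Furstenberg's maximum principle \cite{Fur}, adapted
to cocycles.

\begin{lem}\label{max}
Let $W$ be a standard Borel $H$-space and let
$f\colon Y\times W\to[0,1]$ be Borel, with
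$f(y,w)=\sum_t\rho(t)f(ty,c(t,y)w)$. Suppose that $f(y,\cdot)$ attains
its maximum $m(y)$. Then $m$ is invariant and the sets of maximizers
form an equivariant family. In particular, if $\sum_wf(y,w)\le1$ and
$m$ is not almost everywhere zero, then some cover lying over $Y$ has
an equivariant map to $W$.
\end{lem}

\begin{proof}
The function $m$ is measurable, and $m\le Pm$, where
$Pm(y)=\sum\rho(t)m(ty)$. Integration gives $m=Pm$, whence
$\sum\rho(t)\int|m(ty)-m(y)|^2dy=2\langle m,m-Pm\rangle=0$. If now
$f(y,w)=m(y)$, every term $f(ty,c(t,y)w)$ must equal $m(y)$. For the
last assertion take the cover $\{(y,w)\mid f(y,w)=m(y)\ge1/j\}$ with
$j$ large; its fibres have at most $j$ points.
\end{proof}

Call a Borel set $\Rel\subseteq H\times H$ \emph{acyclic} if
$g_j\cdots g_1\ne1$ whenever $j\ge2$ and $(g_{i+1},g_i)\in\Rel$ for all
$i<j$. A statement holds for \emph{$m,n$ large and far apart} if it
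holds when $m,n$ lie in our subsequence, the smaller is large enough,
and the larger is large enough in terms of the smaller.

\begin{lem}\label{pingpong}
Let $\theta=1/(1000|F|)$. There is no acyclic $\Rel$ such that, for
$m,n$ large and far apart,
\[
(\rho_n\times\rho_m\times dy)
\{(s,t,y)\mid(c(s,ty),c(t,y))\notin\Rel\}<\theta.
\]
\end{lem}

\begin{proof}
Otherwise choose $n_1,\dots,n_4$ so that the inequality holds for every
ordered pair of distinct $n_i$. Draw $s_i$ independently from
$\rho_{n_i}$. Let $B$ be the set of $y$ for which
$(c(s,ty),c(t,y))\notin\Rel$ for some $s=s_i^{\pm1}$ and $t=s_j^{\pm1}$
with $i\ne j$. Its expected measure is less than $48\theta$, so we can
fix $s_i$ for which its measure is less than $48\theta$. Put
$a=s_1s_2$ and $b=s_3s_4$. Let $X_1$ be the image of $Y$, and remove
from it the image of
\[
B\cup s_2^{-1}B\cup s_1B\cup s_4^{-1}B\cup s_3B
\]
to obtain $X_0$. Then $\mu(X_1\setminus X_0)<\mu(X_1)/4$, so the
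sources of $a\cap\G|_{X_0}$ and $b\cap\G|_{X_0}$ have total measure
greater than $\mu(X_1)$.

Suppose that a nonempty reduced word in these two bisections is defined
at $x$, and lift $x$ to $Y$. Spelled in the $s_i^{\pm1}$, the word has
distinct indices on consecutive letters, and the lifted path avoids
$B$. Since $\Rel$ is acyclic, $c$ is not $1$ on this path, so the
corresponding arrow of $\G$ is not a unit. We have found a forest over
$X_1$ which contradicts thinness.
\end{proof}

\section{The measured Tits alternative}

\begin{thm}\label{tits}
Every group in $\Cl$ satisfies the measured Tits alternative.
\end{thm}

We will show that a cocycle with no invariant structure makes
independent random walks play ping-pong, against Lemma~\ref{pingpong}.
For groups, this approach to the Tits alternative goes back to
Guivarc'h \cite{Gui}; see also \cite{Aou}. In the next two propositions
$\G$ is thin, $0<\mu(X)<\infty$, and $Y$ is a cover.

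\begin{prop}\label{hyp}
Let a countable group $G$ act on a countable hyperbolic graph $T$, on a
countable set $L$, and by homeomorphisms on a compact metrizable space
$Z$. Fix $o\in T$ and $z_0\in Z$. Suppose that
$\beta\colon Z\to L\sqcup\partial T$ is Borel and equivariant, and that
$g_no\to\beta(z)$ whenever $g_nz_0\to z$ and $\beta(z)\in\partial T$.
Then for every cocycle $c\colon\G\ltimes Y\to G$, some cover over $Y$
has an equivariant map to $L\sqcup\partial T$.
\end{prop}

\begin{proof}
Let $\nu_y$ be a limit field. If $\beta_*\nu_y$ has atoms for a set of
$y$ of positive measure, apply Lemma~\ref{max} to their masses. Suppose
instead that $\beta_*\nu_y$ is almost always nonatomic, and hence
carried by $\partial T$.

Write $(\cdot|\cdot)$ for the Gromov product at $o$, and let $\kappa$
be the constant in the four-point condition. Let $\Omega_R$ be the
closure of $\{(gz_0,g'z_0)\mid(go|g'o)\ge R-\kappa\}$. If $(z,z')$ lies
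in every $\Omega_R$ and $\beta(z),\beta(z')\in\partial T$, then
$\beta(z)=\beta(z')$. So we can choose $R$ with
$\int(\nu_y\times\nu_y)(\Omega_R)^{1/2}dy<\theta/2$. Define
\[
\Rel=\{(g,h)\mid(g^{-1}o|ho)\le R,\ \
d(o,go)>2R+2\kappa,\ \ d(o,ho)>2R+2\kappa\}.
\]
This set is acyclic. Indeed, consider a chain of points $x_i$ with
$(x_{i-1}|x_{i+1})_{x_i}\le R$ and $d(x_i,x_{i+1})>2R+2\kappa$. The
four-point condition gives inductively
$(x_0|x_{i+1})_{x_i}\le R+\kappa$, so $d(x_0,x_i)$ is strictly
increasing.

The closure of $\{gz_0\mid d(o,go)\le2R+2\kappa\}$ misses
$\beta^{-1}(\partial T)$. By \eqref{port}, the distance conditions
therefore fail with probability tending to $0$. For each $h$, the
closure $E$ of $\{gz_0\mid(go|ho)>R\}$ satisfies
$E\times E\subseteq\Omega_R$. For fixed $t$, \eqref{port} thus bounds
by $\theta/2$ the upper limit, as $n\to\infty$, of the probability that
$(c(s,ty),c(t,y))$ violates the first condition. Averaging over $t$
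gives the inequality of Lemma~\ref{pingpong} when $n$ is the larger
index. The other case follows because the $\rho_n$ are symmetric and
$\Rel$ is invariant under $(g,h)\mapsto(h^{-1},g^{-1})$. This is a
contradiction.
\end{proof}

Now let $k$ be $\R$, or a complete discretely valued field with
countable residue field, valuation ring $\mathcal O$ and uniformizer
$\varpi$. Such a field is separable but need not be locally compact.
Give $k^d$ and its exterior powers the Euclidean norm in the first case
and the maximum norm in the second. Let $K_d$ be the isometry group,
namely $\mathrm O(d)$ or $\GL_d(\mathcal O)$. The Cartan decomposition
assigns to $g\in\GL_d(k)$ singular values
$\sigma_1\ge\dots\ge\sigma_d$ with
$\|\wedge^jg\|=\sigma_1\cdots\sigma_j$. We put
\[
\Delta_j(g)=\|\wedge^jg\|/\|g\|^j,
\quad\text{so that}\quad1=\Delta_1\ge\dots\ge\Delta_d.
\]
We need a crude form of the avalanche principle of \cite{GS}.

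\begin{lem}\label{aval}
Let $0<\eta\le1$, and let $h_1,\dots,h_j$ be invertible matrices of
size at least $2$ with $\sigma_2(h_i)\le\eta^2\sigma_1(h_i)/100$ and
$\|h_{i+1}h_i\|\ge\eta\|h_{i+1}\|\|h_i\|$. Then $h=h_j\cdots h_1$ is
not a scalar.
\end{lem}

\begin{proof}
Scale so that $\|h_i\|=1$, and write $h_i=\ell_i(\cdot)v_i+e_i$ with
$\|\ell_i\|=\|v_i\|=1$ and $\|e_i\|\le\eta^2/100$. Then
$|\ell_{i+1}(v_i)|\ge49\eta/50$. If $u\ne0$ and
$|\ell_i(u)|\ge\eta\|u\|/2$, then $h_iu=\ell_i(u)(v_i+z)$ with
$\|z\|\le\eta/50$. Hence $\|h_iu\|\ge\eta\|u\|/3$ and
$|\ell_{i+1}(h_iu)|\ge\eta\|h_iu\|/2$. By induction
$\|h\|\ge(\eta/3)^j$, so
$\|\wedge^2h\|\le(\eta^2/100)^j<\|h\|^2$.
\end{proof}

For $d=d_1+\dots+d_r$, the \emph{block group} consists of the block
upper triangular matrices whose $i$th diagonal block lies in
$k^\times K_{d_i}$ for each $i$.

\begin{prop}\label{lin}
Every cocycle $c\colon\G\ltimes Y\to\GL_d(k)$ is cohomologous, on some
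cover over $Y$, to a cocycle with values in a block group.
\end{prop}

\begin{proof}
We use induction on $d$, the case $d=1$ being trivial. If some cover
over $Y$ carries an equivariant field of proper nonzero subspaces, we
may take their dimension to be constant and make $c$ block triangular.
We then apply the inductive hypothesis to the two diagonal blocks in
turn. So assume that no such field exists. Taking annihilators, the
same holds for the inverse transpose cocycle $c^\vee$.

For $g\in\GL_d(k)$ put $N_g(v)=\|gv\|/\|g\|$, and let $\N$ be the
closure of these norms under pointwise convergence. It is a compact
metrizable space of seminorms. Each $N\in\N$ has supremum $1$ on the
unit ball: in the real case the convergence is locally uniform, and in
the other case this supremum is the maximum over the standard basis.
The group $\GL_d(k)$ acts continuously on $\N$, with $gN$ the
normalization of $N\circ g^{-1}$, and $g^{-1}N_1=N_g$. Choose a
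subsequence along which $c$ and $c^\vee$ have limit fields $\nu_y$ and
$\nu_y^\vee$ for the base point $N_1$, and along which the law of
$(\Delta_j(c(s,y)))_{j\le d}$ under $\rho_n\times dy$ converges to a
measure $q$ on $[0,1]^d$.

\emph{Step 1: the bounded case.}
All norms on $k^d$ are equivalent, so the set $\N^\circ$ of norms in
$\N$ is the union of the closed sets $\{N\ge\eta N_1\}$, $\eta>0$. It
is also the orbit $\GL_d(k)/k^\times K_d$ of $N_1$. Indeed, in the real
case $N^2$ is a quadratic form, and in the other case $N$ takes values
in $|k|$ and its unit ball is a lattice.

Suppose that $\nu_y(\N^\circ)>0$ on a set of positive measure. If
$k\ne\R$, then $\N^\circ$ is countable, and we apply Lemma~\ref{max} to
the masses of its points. If $k=\R$, then $\N^\circ$ is a symmetric
space of nonpositive curvature. In that case we apply the lemma to
\[
f(y,w)=\int_{\N^\circ}e^{-\operatorname{dist}(w,N)}\,d\nu_y(N)
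\]
and, where $f(y,\cdot)\ne0$, take the circumcentre of the compact set
of maximizers. Either way some cover maps equivariantly to $\N^\circ$.
There $c$ is cohomologous to a cocycle in $k^\times K_d$, as required.

It remains to derive a contradiction when $\nu_y(\N^\circ)=0$ almost
everywhere. Since $\Delta_d(g)>\eta$ implies $N_g\ge\eta N_1$,
\eqref{port} then shows that $q\{\Delta_d=0\}=1$.

\emph{Step 2: small values of the seminorms.}
We claim that, for almost every $y$,
\begin{equation}\label{proper}
\lim_{\eta\to0}\ \sup_{\|v\|=1}\nu_y\{N\mid N(v)\le\eta\}=0.
\end{equation}
Put $f(y,W)=\nu_y\{N\mid N|_W=0\}$ for subspaces $W$. Let $l$ be the
largest integer such that, for a set of $y$ of positive measure,
$f(y,W)>0$ for some $W$ of dimension $l$. Then $l<d$. By maximality,
the sets belonging to distinct $l$-dimensional subspaces have null
intersections, so $\sum_{\dim W=l}f(y,W)\le1$. By \eqref{stat} and
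Lemma~\ref{max}, some cover carries an equivariant field of
$l$-dimensional subspaces. Hence $l=0$.

Now draw $d$ seminorms independently from $\nu_y$. Almost surely each
one lowers the dimension of the common kernel until it is zero. Their
maximum is then a norm, and so it has a positive infimum on the unit
sphere. The $d$th power of the supremum in \eqref{proper} is at most
the probability that this infimum is at most $\eta$. This proves
\eqref{proper}, and the same proof applies to $\nu^\vee_y$.

\emph{Step 3: products do not cancel.}
Fix $\epsilon>0$. Choose $0<\eta<1$ so that the supremum in
\eqref{proper} has integral less than $\epsilon$, for both $\nu$ and
$\nu^\vee$. Let $(s,t,y)$ have law $\rho_n\times\rho_m\times dy$, and
put $x=ty$, $g=c(s,x)$ and $h=c(t,y)$. For $m,n$ large and far apart,
we claim that
\begin{equation}\label{nocancel}
\|gh\|>\eta\|g\|\|h\|
\end{equation}
with probability greater than $1-\epsilon$.

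For fixed $t$, the matrix $h$ is a function of $x$. Choose measurably a
unit vector $u$ with $\|hu\|=\|h\|$, and let $v(x)$ be a unit multiple
of $hu$. Failure of \eqref{nocancel} implies $N_g(v(x))\le\eta$. So
\eqref{port} and an average over $t$ prove the claim when $n$ is the
larger index. When $m$ is the larger index, fix $s$ instead and argue
in the same way with
$(gh)^{\mathsf T}=c^\vee(t^{-1},x)\,g^{\mathsf T}$, noting that
$(t^{-1},x)$ has law $\rho_m\times dy$.

\emph{Step 4: the three ranks agree.}
For $1\le r<d$ let $q_r=q\{\Delta_r>0=\Delta_{r+1}\}$, so that
$\sum q_r=1$. We may take $\eta$ in Step~3 so small that also
$q\{\Delta_r>\eta,\ \Delta_{r+1}=0\}>q_r-\epsilon$ for each $r$. For
$1\le r<d$, put $\ind(g)=r$ if
\[
\Delta_r(g)>\eta\quad\text{and}\quad
\Delta_{r+1}(g)<\eta^{2d+2}/100.
\]
There is at most one such $r$; if there is none, put $\ind(g)=0$.

These conditions are open, and $gh=c(st,y)$. By \eqref{cesaro}, for
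$m,n$ large and far apart the laws of $\ind(g)$, $\ind(h)$ and
$\ind(gh)$ are therefore all within $O(\epsilon)$ of $(q_r)$, with
implied constants depending only on $d$. Outside an event of
probability $O(\epsilon)$, the three indices are nonzero and
\eqref{nocancel} holds. In that case
$\Delta_j(gh)\le\eta^{-d}\Delta_j(g)\Delta_j(h)$ for all $j$, and so
\[
\ind(gh)\le\min(\ind(g),\ind(h)).
\]
The three expectations differ by $O(\epsilon)$. Consequently, with
probability $1-O(\epsilon)$ the pair $(g,h)$ lies in
\[
\Rel=\{(g,h)\mid\ind(g)=\ind(h)=\ind(gh)\ne0
\text{ and \eqref{nocancel} holds}\}.
\]

Along a chain in $\Rel$ the index has a constant value $r$. For a
consecutive pair $(g,h)$ in the chain,
\[
\|\wedge^r(gh)\|>\eta^{r+1}\|g\|^r\|h\|^r
\ge\eta^d\|\wedge^rg\|\|\wedge^rh\|,
\]
and each member $g$ of the chain satisfies
\[
\frac{\sigma_2(\wedge^rg)}{\sigma_1(\wedge^rg)}
=\frac{\sigma_{r+1}(g)}{\sigma_r(g)}
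\le\frac{\Delta_{r+1}(g)}{\Delta_r(g)^2}<\frac{\eta^{2d}}{100}.
\]
By Lemma~\ref{aval}, applied to the $r$th exterior powers with
$\eta^d$ in place of $\eta$, the set $\Rel$ is acyclic. For small
$\epsilon$ this contradicts Lemma~\ref{pingpong}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tits}]
It suffices to treat countable groups. Let $c\colon\G\to G$ be a
cocycle on a thin groupoid. By Lemma~\ref{local}, to prove that $c$ is
$L$-amenable we may assume $0<\mu(X)<\infty$ and need only find a cover
on which it is $L$-amenable.

Amenable groups satisfy the alternative by Reiter's condition. The
alternative passes to a subgroup $H$ of $G$, since there is an
$H$-equivariant map $G\to H$. It passes to an increasing union
$\bigcup G_n$ by a diagonal argument over the groupoids $c^{-1}(G_n)$.
It passes to extensions by Lemma~\ref{stab}, with $L$ the quotient
group.

\emph{Linear groups.}
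Suppose first that $G\subseteq\GL_d(k)$. By Proposition~\ref{lin}, on
some cover $c(s,y)=b(sy)c'(s,y)b(y)^{-1}$ with $c'$ in a block group
$P$.

If $k=\R$ and $G=\GL_d(\Z)$, then $P$ is an amenable Lie group. Take
probability measures $m_n$ on $P$ with $\|pm_n-m_n\|\to0$ for all
$p\in P$. Pushing $b(y)m_n$ forward by a $G$-equivariant Borel map
$\GL_d(\R)\to G$ shows that $c$ is amenable. So $\GL_d(\Z)$ satisfies
the alternative.

If $k\ne\R$, let $L_k$ be the countable set of $\mathcal O$-lattices in
$k^d$. A fixed $p\in P$ acts on the lattices
$\bigoplus_i\varpi^{n_i}\mathcal O^{d_i}$ by a fixed translation of
$(n_i)$, provided all differences $n_{i+1}-n_i$ are large. Let $m_n$ be
uniform on those lattices with $2in\le n_i<(2i+1)n$ for all $i$. Then
$\|pm_n-m_n\|_1\to0$, and the measures $b(y)m_n$ show that $c$ is
$L_k$-amenable.

We reach general fields through valuations, as in \cite{GHW,GTY}. By
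passing to finitely generated subgroups and restricting scalars, it is
enough to treat subgroups of $\GL_d(F_m)$, where
$F_m=F_0(t_1,\dots,t_m)$ and $F_0$ is a prime field. We use induction
on $m$, for all $d$ at once, and may assume at each stage that $G$ is
finitely generated. A finite field $F_0$ gives finite groups. In the
remaining cases $G\subseteq\GL_d(D)$, where $D=\Z[1/f]$ if $m=0$ and
$D=F_{m-1}[t_m,1/f]$ if $m>0$. Let $k$ run over the completions of
$F_m$ at the prime factors of $f$ and, if $m>0$, at $t_m=\infty$. Put
$L=\prod_kL_k$. Taking product measures shows that $c$ is
$L$-amenable.

The entries of the matrices in a stabilizer $G_l$ are bounded at each
of these places. If $m=0$ they have bounded denominators, so $G_l$
preserves a lattice in $\mathbb Q^d$ and embeds in $\GL_d(\Z)$. If
$m>0$ they lie in a finite-dimensional $F_{m-1}$-subspace of $D$. Then
$G_l$ spans a finite-dimensional $F_{m-1}$-algebra, so it is linear
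over $F_{m-1}$. In both cases Lemma~\ref{stab} applies.

\emph{Hyperbolic groups.}
Apply Proposition~\ref{hyp} with $T$ a Cayley graph, $L=G$,
$Z=G\cup\partial G$ and $\beta$ the identity. Shrinking the cover, we
get an equivariant map to $L$ or to $\partial T$. In the first case,
point masses show that $c$ is $L$-amenable. In the second case, choose
a quasi-invariant measure on $\partial T$ which dominates the image of
$dy$. The action on this measure space is amenable
\cite[Section~5.3]{BO}, so there are asymptotically equivariant maps
$\partial T\to\Prob(G)$, and we compose with them.

\emph{Amalgams and HNN extensions.}
It suffices to treat a group acting on a countable tree $T$ whose
vertex stabilizers satisfy the alternative. Let $L$ be the vertex set,
give $Z=L\cup\partial T$ the compact topology generated by the
half-trees \cite[Section~5.2]{BO}, and let $\beta$ be the identity.
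Given an equivariant field of ends, take uniform measures on long
initial segments of the rays from $o$ to these ends. Thus both outcomes
of Proposition~\ref{hyp} give $L$-amenability, and Lemma~\ref{stab}
applies.

\emph{Mapping class groups.}
Boundary components contribute only an abelian normal subgroup, so
consider a surface of genus $g$ with $n$ punctures. We use induction on
$3g-3+n$. If this is at most $1$, then $G$ is virtually free. Otherwise
let $T$ be the curve graph, which is hyperbolic \cite{MM}. Let $Z$ be
the space of projective measured laminations, let $z_0=o$ be a curve,
and let $L$ be the disjoint union of $G$ and the set of nonempty
multicurves.

For $\lambda\in Z$, let $C_\lambda$ be the set of curves having zero
intersection number with $\lambda$. If $C_\lambda\ne\emptyset$, let
$\beta(\lambda)$ consist of the members of $C_\lambda$ which have zero
intersection with every member. This multicurve is nonempty, since it
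contains the closed leaves of $\lambda$ and the essential boundary
curves of the subsurfaces filled by its other components. If
$C_\lambda=\emptyset$, the support of $\lambda$ is minimal and filling.
By Klarreich's theorem \cite{Kla,Ham06} it defines a point
$\beta(\lambda)\in\partial T$, and curves converging to $\lambda$ in
$Z$ converge to $\beta(\lambda)$. So Proposition~\ref{hyp} applies.

The action of $G$ on $\partial T$ is amenable for every quasi-invariant
measure \cite{Kid,Ham09}. As for hyperbolic groups, it follows that $c$
is $L$-amenable. The stabilizer of a multicurve has a subgroup of
finite index which maps, with abelian kernel, into a product of mapping
class groups of lower complexity. Lemma~\ref{stab} completes the
induction.
\end{proof}

\section{Weak containment}

\begin{defn}
An action of $G$ on a von Neumann algebra $M$ has the \emph{commutant
property} if, for every covariant representation $(\pi,u)$ with $\pi$
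normal and unital, there is a unital positive map
$\phi\colon\ell^\infty(G)\to\pi(M)'$ such that
$\phi(g\cdot f)=u_g\phi(f)u_g^*$.
\end{defn}

This is a variant of the commutant amenability of \cite{BEW}.

\begin{thm}\label{main}
Let $G$ be an exact discrete group which satisfies the measured Tits
alternative, for example any group in $\Cl$. Let $\alpha$ be an action
of $G$ on a $C^*$-algebra $A$. Then the regular representation
$A\times_\alpha G\to A\times_{\alpha,r}G$ is an isomorphism if and only
if $\alpha$ is amenable.
\end{thm}

Here is the plan. Weak containment gives the commutant property for
$A^{**}$, whereas amenability calls for a map into the centre. In
general there is no equivariant way to pass from a commutant to its
centre. After enlarging the algebra we will have an invariant
centre-valued trace, but it is unbounded. Along a forest, however,
there are no relations to respect, so each generator can be corrected
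separately to preserve a given finite projection. This produces a
covariant representation in which the trace can be used.

\begin{lem}\label{enlarge}
If $\alpha$ has weak containment, then there is an action of $G$ on a
von Neumann algebra $M$ of type $\mathrm{II}_\infty$ such that:
\begin{enumerate}
\item it has the commutant property;
\item it preserves faithful normal semifinite traces $\tau$ on $M$ and
$\mu$ on $Z(M)$;
\item if its restriction to $Z(M)$ is amenable, then so is $\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
We write $\alpha$ for all the actions that occur. First, $M_0=A^{**}$
has the commutant property. Indeed, by weak containment $\pi\times u$
is a nondegenerate representation of $A\times_rG$, and this algebra
sits nondegenerately in $(A\otimes\ell^\infty(G))\times_rG$. By
Arveson's theorem, the representation of the smaller multiplier algebra
extends to a unital completely positive map on the larger one. Since
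$A$ and $G$ lie in its multiplicative domain, its restriction to
$\ell^\infty(G)$ is the required map.

Next, suppose that $Q\subseteq Q_1$ is an equivariant inclusion, and
that $Q_1$ is generated by $Q$ and an amenable discrete group of
unitaries $v$ which normalize $Q$ and satisfy $\alpha_g(v)v^*\in Q$.
Then the commutant property passes from $Q$ to $Q_1$. To see this, let
$(\pi,u)$ be covariant for $Q_1$. The automorphisms $\Ad\pi(v)$ of
$\pi(Q)'$ commute with the $\Ad u_g$. Averaging them with an invariant
mean gives an equivariant conditional expectation
$\pi(Q)'\to\pi(Q_1)'$.

We make three such extensions. Let
$M_1=M_0\rtimes_{\sigma^\varphi}\R$ be the continuous core. The action
extends canonically by
$\alpha_g(\lambda_t)=[D\varphi\circ\alpha_g^{-1}:D\varphi]_t\lambda_t$;
this extension preserves the canonical trace $\tau_1$ and commutes with
the dual flow \cite[Chapter~XII]{Tak}.

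Choose a faithful normal semifinite trace $\mu_1$ on $Z(M_1)$, and
write $\mu_1\circ\alpha_g^{-1}=\mu_1(h_g\,\cdot)$. Let
$M_2=M_1\mathbin{\bar\otimes}L^\infty(\R)$, let $D$ be the function
$r\mapsto e^r$, and extend the action by
$\alpha_g(D^{it})=h_g^{it}D^{it}$. On the centre this is the Maharam
extension. It preserves $\tau_1\otimes dr$ on $M_2$ and
$\mu=\mu_1\otimes e^{-r}dr$ on $Z(M_2)$, and it commutes with the
translation flow.

Finally let $M$ be the tensor product of $M_2$ with the hyperfinite
$\mathrm{II}_\infty$ factor, on which $G$ acts trivially. That factor
is generated by an amenable group of unitaries, so (1) and (2) hold.
For $i=0,1$, the algebra $Z(M_i)$ is the fixed-point algebra of a flow
on $Z(M_{i+1})$ commuting with $G$. Averaging twice gives an
equivariant conditional expectation of $Z(M)=Z(M_2)$ onto $Z(M_0)$,
and (3) follows.
\end{proof}

Let $M$ be as in the lemma, and suppose that $G$ is countable. Let
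$z\in Z(M)$ be a nonzero projection with $\mu(z)<\infty$. Its
translates generate an algebra $L^\infty(X,\mu)\subseteq Z(M)$ with
unit $\bigvee_g\alpha_g(z)$, where $G$ acts on the standard
$\sigma$-finite space $X$ preserving $\mu$.

Consider a forest in $G\ltimes X$, over a set $Y$, whose bisections
have the form $\{g_i\}\times Y_i$. Since $M$ is of type
$\mathrm{II}_\infty$, it has a projection $p$ with
$\tau(pb)=\mu(1_Yb)$ for all $b\in Z(M)_+$. By invariance of $\tau$ and
$\mu$, the finite projections $\alpha_{g_i}(p1_{Y_i})$ and
$p1_{g_iY_i}$ have the same centre-valued trace. So there are
$v_i\in M$ with
\[
v_iv_i^*=\alpha_{g_i}(p1_{Y_i}),\qquad v_i^*v_i=p1_{g_iY_i}.
\]
Let $M$ act on $K=L^2(M,\tau)p$ on the left, and put
$w_i\xi=\alpha_{g_i}(\xi)v_i$. Then $w_i$ is a partial isometry on $K$
with initial projection $1_{Y_i}$ and final projection $1_{g_iY_i}$,
and $w_ia=\alpha_{g_i}(a)w_i$ for $a\in M$.

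\begin{lem}\label{dilate}
There are a normal covariant representation $(\pi,u)$ of $M$ on a
Hilbert space $\tilde K$ and an $M$-linear isometry
$V\colon K\to\tilde K$ such that $u_{g_i}V1_{Y_i}=Vw_i$ for all $i$.
\end{lem}

\begin{proof}
A word $\omega$ in the bisections and their inverses has a value
$\bar\omega\in G$ and a source $Y_\omega\subseteq Y$; the empty word
has source $Y$. The corresponding product $w_\omega$ of the $w_i$ and
$w_i^*$ is a partial isometry with initial projection $1_{Y_\omega}$.
Cancelling letters in $\omega$ only extends $w_\omega$. By the forest
condition, distinct reduced words with the same value have disjoint
sources, and hence disjoint ranges.

Let $w(g)$ be the sum of the $w_\omega$ over the reduced words with
$\bar\omega=g$, and let $D(g)$ be the union of their sources. Then
$w(g)$ is a partial isometry with initial projection $1_{D(g)}$, and
\[
w(1)=1,\quad w(g)^*=w(g^{-1}),\quad w(g)w(h)=w(gh)1_{D(h)},\quad
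w(g)a=\alpha_g(a)w(g).
\]
On $\mathbb C[G]\odot K$ put
$\langle g\otimes\xi,h\otimes\xi'\rangle
=\langle w(h^{-1}g)\xi,\xi'\rangle$.

To see that this form is positive, let $S\subseteq G$ be finite.
Partition $X$ into finitely many sets $E$ so that, for all $g,h\in S$,
the set $g^{-1}E$ is contained in or disjoint from $D(h^{-1}g)$. For
each $E$, containment defines an equivalence relation on
$\{g\in S\mid g^{-1}E\subseteq Y\}$. Choosing a representative $g_C$ of
each class $C$, we get
\[
\Big\langle\sum_{g\in S}g\otimes\xi_g,\sum_{g\in S}g\otimes\xi_g
\Big\rangle
=\sum_E\sum_C\Big\|\sum_{g\in C}w(g_C^{-1}g)1_{g^{-1}E}\,\xi_g\Big\|^2.
\]

Let $\tilde K$ be the Hausdorff completion, and define
\[
\pi(a)(h\otimes\xi)=h\otimes\alpha_h^{-1}(a)\xi,\qquad
u_g(h\otimes\xi)=gh\otimes\xi,\qquad V\xi=1\otimes\xi.
\]
Applying $\pi(a)$ multiplies each inner sum above by
$\alpha_{g_C}^{-1}(a)$, so $\pi(a)$ is bounded. The formulas show that
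$\pi$ is a normal $*$-representation and that $(\pi,u)$ is covariant.
Finally $V^*u_{g_i}V1_{Y_i}=w(g_i)1_{Y_i}=w_i$ is isometric on
$1_{Y_i}K$, which gives the last assertion.
\end{proof}

\begin{prop}\label{thin}
If $G$ is exact, then $G\ltimes X$ is thin.
\end{prop}

\begin{proof}
Cutting the bisections of a forest into pieces gives another forest.
With an arbitrarily small loss of cost, we may therefore assume that a
given forest has the form considered above. Take $(\pi,u)$ and $V$ from
Lemma~\ref{dilate}, and take $\phi$ from the commutant property.

For $f\in\ell^\infty(G)$, the operator $V^*\phi(f)V$ commutes with $M$,
so it is right multiplication by some $\psi(f)\in pMp$. Define a unital
positive map $\Psi\colon\ell^\infty(G)\to L^\infty(Y)$ by
\[
\int_Y\Psi(f)b\,d\mu=\tau(\psi(f)b)\qquad(b\in L^\infty(Y)).
\]
Let $b\in L^\infty(Y_i)$, and regard $p$ as a vector in $K$. Since
$w_ip=v_i$, equivariance of $\phi$ and Lemma~\ref{dilate} give
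\begin{align*}
\tau(\psi(f)b)
&=\langle\phi(f)Vbp,V1_{Y_i}p\rangle
=\langle\phi(g_i\cdot f)V\alpha_{g_i}(b)v_i,Vv_i\rangle\\
&=\tau\big(\alpha_{g_i}(b)v_i\psi(g_i\cdot f)v_i^*\big)
=\tau\big(\psi(g_i\cdot f)\alpha_{g_i}(b)\big).
\end{align*}
Thus $\Psi(g_i\cdot f)(g_iy)=\Psi(f)(y)$ for almost every $y\in Y_i$.
Choose $f_h$ as in \eqref{exact} for the set of $g_i$, and put
$\zeta_y(h)=\Psi(f_h)(y)$. These are finitely supported probability
measures on $G$, and by positivity of $\Psi$,
\begin{equation}\label{reiter}
\sum_h|\zeta_y(h)-\zeta_{g_iy}(g_ih)|\le\epsilon\qquad(y\in Y_i).
\end{equation}

For $x\in X$, form a graph on $\{h\in G\mid hx\in Y\}$ with an edge
from $h$ to $g_ih$ whenever $hx\in Y_i$. By the forest condition it has
no cycles, so a finite set of vertices spans no more edges than it has
elements. Apply this to the superlevel sets of $h\mapsto\zeta_{hx}(h)$
and integrate over the level, to get
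\[
\sum_i\sum_{h:\,hx\in Y_i}
\min\big(\zeta_{hx}(h),\zeta_{g_ihx}(g_ih)\big)
\le\sum_{h:\,hx\in Y}\zeta_{hx}(h).
\]
Now integrate over $x$ and substitute $y=hx$ in each term. The right
side becomes $\mu(Y)$, and by \eqref{reiter} the left side is at least
$(1-\epsilon)\sum_i\mu(Y_i)$. Let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Groups in $\Cl$ are exact and satisfy the alternative by
Theorem~\ref{tits}. Amenability implies weak containment by
\cite[Proposition~4.8]{AD87}. For the converse we may assume that $G$
is countable. Indeed, weak containment passes to subgroups of a
discrete group, because their full and reduced crossed products embed
in those by $G$, and \eqref{amen} can be checked on finitely many group
elements at a time.

Let $M$ be as in Lemma~\ref{enlarge}, and let $z$ and $X$ be as above.
By Proposition~\ref{thin} and the measured Tits alternative, the
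cocycle $G\ltimes X\to G$, $(g,x)\mapsto g$, is amenable, say by means
of $\zeta^n\colon X\to\Prob(G)$. Define $\xi_n(h)\in Z(M)$ by
$\xi_n(h)(x)=\zeta^n_x(h)^{1/2}$. Then
\[
\sum_h\xi_n(h)^2=1_X
\quad\text{and}\quad
\sum_h\xi_n(h)\alpha_g(\xi_n(g^{-1}h))\to1_X
\]
ultraweakly. Since $\mu$ is semifinite, the projections $1_X\ge z$
increase to $1$ as $z$ grows. Truncating the $\xi_n$ to finite
supports, we obtain \eqref{amen} for $Z(M)$. By
Lemma~\ref{enlarge}(3), $\alpha$ is amenable.
\end{proof}

Discreteness cannot be dropped from the theorem, even for linear
groups, in view of the example for $\mathrm{PSL}(2,\mathbb C)$ in
\cite{BEW}. Our method also has a definite limit among discrete groups.
A countable group, regarded as a groupoid over a point, is thin exactly
when it has no free subgroup of rank two. So nonamenable groups without
such subgroups fail the measured Tits alternative, and the theorem says
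nothing about them.

\section{Discrete coactions}

We return to the setting of \cite{EKQ}. A nondegenerate coaction
$(A,G,\delta)$ of a discrete group determines a Fell bundle $\A$ of
spectral subspaces, with canonical surjections
$C^*(\A)\to A\to C^*_r(\A)$, and every Fell bundle over $G$ arises in
this way \cite{EQ}. Recall from \cite{Exe} that $\A$ has the
\emph{approximation property} if there is a net of finitely supported
functions $\xi_i$ from $G$ to the unit fibre $A_e$ such that
$\sup_i\|\sum_h\xi_i(h)^*\xi_i(h)\|<\infty$ and
$\sum_h\xi_i(gh)^*a\,\xi_i(h)\to a$ for all $g\in G$ and $a\in A_g$.

\begin{thm}
Let $G$ be as in Theorem~\textup{\ref{main}}, and let $(A,G,\delta)$ be
a nondegenerate coaction with Fell bundle $\A$. The following are
equivalent:
\begin{enumerate}
\item $\delta$ is both maximal and normal;
\item the regular representation $C^*(\A)\to C^*_r(\A)$ is an
isomorphism;
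\item the dual action $\hat\delta$ on $A\times_\delta G$ is amenable;
\item $\A$ has the approximation property.
\end{enumerate}
If $A_e$ is nuclear, these conditions hold if and only if $A$ is
nuclear.
\end{thm}

\begin{proof}
The coaction is maximal exactly when $C^*(\A)\to A$ is injective
\cite[Proposition~4.2]{EKQ}, and normal exactly when $A\to C^*_r(\A)$
is injective \cite{EQ}. So (1) and (2) are equivalent.

By \cite[Proposition~2.2]{EKQ}, the regular representation of
$A\times_\delta G\times_{\hat\delta}G$ has the same kernel as the
composite of the canonical surjections
\[
A\times_\delta G\times_{\hat\delta}G\longrightarrow
A\otimes\mathcal K(\ell^2(G))\longrightarrow
A^n\otimes\mathcal K(\ell^2(G)),
\]
where $A^n$ is the normalization. Thus (1) says that $\hat\delta$ has
weak containment, which is equivalent to (3) by Theorem~\ref{main}.

The system $(A\times_\delta G,\hat\delta)$ is the algebra of kernels of
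$\A$ with its canonical action \cite{Aba}. By \cite{ABF}, that action
is amenable if and only if $\A$ has the approximation property. The
same paper shows that, when $A_e$ is nuclear, this happens if and only
if $C^*_r(\A)$ is nuclear. The last assertion follows, because
$C^*_r(\A)$ is a quotient of $A$ and equals $A$ under (2).
\end{proof}

\end{document}
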